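\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{A subexponential bound for an almost monochromatic $K_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $2^{k^{o(1)}}$ vertices suffice to force a $K_4$ with at most two colors in any $k$-edge-coloring of a complete graph. This improves the exponential bound of Fox and Sudakov and confirms their conjecture that the growth is subexponential. A bound of the same form holds for a $K_{2^h}$ with at most $h$ colors. It follows that the Erd\H{o}s--Gy\'arf\'as function $f(n,p,q)$ is polylogarithmic in $n$ exactly when $q\le\lceil\log_2 p\rceil$.
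\end{abstract}

\section{Introduction}

An edge-coloring of $K_n$ is a \emph{$(p,q)$-coloring} if any $p$ vertices span at least $q$ colors, and $f(n,p,q)$ denotes the least number of colors that such a coloring can have. For $q=2$ this function is inverse to the multicolor Ramsey number of $K_p$. The general problem goes back to Erd\H{o}s and Shelah (see \cite{Er}). Erd\H{o}s and Gy\'arf\'as \cite{ErGy} studied it systematically and located several values of $q$ at which the growth in $n$ changes. They showed, for instance, that $f(n,p,p)$ is at least a positive power of $n$. Conlon, Fox, Lee and Sudakov \cite{CFLS1} proved that $f(n,p,p-1)=n^{o(1)}$, so the polynomial range begins at $q=p$. At the other end, $f(n,p,q)=O(\log n)$ for $q\le\lceil\log p\rceil$. (Logarithms are to base $2$.)

The smallest case between these two ranges is $f(n,4,3)$. Write $g(k)$ for the largest $n$ such that $K_n$ has a $(4,3)$-coloring with $k$ colors. A construction of Mubayi \cite{Mu} gives $g(k)\ge 2^{c(\log k)^2}$. Kostochka and Mubayi \cite{KoMu} lowered the bound $k^{O(k)}$ given by Ramsey's theorem to $(\log k)^{O(k)}$. Fox and Sudakov \cite{FoSu} then proved $g(k)<2^{2000k}$ for large $k$ and conjectured that $g(k)$ is subexponential. To our knowledge their bound has not been improved. Even for the easier problem of finding two colors whose union has chromatic number at least four, the best bound we know of is $2^{O(\sqrt{k\log k})}$, due to Conlon, Fox, Lee and Sudakov \cite{CFLS2}. We prove the conjecture with a bound that is smaller than $2^{k^\varepsilon}$ for every fixed $\varepsilon>0$ and large $k$.

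\begin{theorem}\label{main}
There is a constant $C$ such that for all $k\ge4$,
\[ g(k)<2^{2^{C(\log k\log\log k)^{2/3}}}. \]
\end{theorem}

This is the case $h=2$ of the following more general result.

\begin{theorem}\label{tree}
For each $h\ge1$ there is a constant $C$ with the following property. If $k\ge4$ and $\log\log n\ge C(\log k\log\log k)^{2/3}$, then every $k$-edge-coloring of $K_n$ has distinct vertices $x_v$, $v\in\{0,1\}^h$, such that the color of $x_vx_{v'}$ depends only on the first coordinate in which $v$ and $v'$ differ.
\end{theorem}

Theorem \ref{tree} also shows where the logarithmic range ends, for every $p$.

\begin{corollary}\label{threshold}
Fix $p\ge3$ and $2\le q\le\binom p2$. If $q\le\lceil\log p\rceil$, then $f(n,p,q)\le\lceil\log n\rceil$. Otherwise there is $c=c(p)>0$ such that for large $n$,
\[ f(n,p,q)\ge 2^{c(\log\log n)^{3/2}/\log\log\log n}=(\log n)^{\omega(1)}. \]
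\end{corollary}

We prove Theorem \ref{tree} in Section \ref{sec:proof}, deduce Corollary \ref{threshold} in Section \ref{sec:threshold}, and discuss the remaining gap in Section \ref{sec:remarks}. No effort is made to optimize constants. A \emph{measure} is a nonnegative function on a finite set. We write $|m|$ for its total mass, $\|\cdot\|$ for the $\ell_1$-norm, and $\mu_X$ for the uniform distribution on $X$. The \emph{depth} of a nonempty set $U\subset X$ in $X$ is $\log(|X|/|U|)$. For a function $F$, the averages over $U$ and over $U\times W$ are written $F(U)$ and $F(U,W)$.

\section{Proof of Theorem \ref{tree}}\label{sec:proof}

We start with an outline. By induction on $h$ we find a \emph{cluster}: a family of $2^h$ large sets joined by pseudorandom graphs in the required colors. The induction step needs two clusters that use the same colors and are joined to each other by a single color. If a color fails to join two such clusters, then it is denser by a constant factor on some smaller pair of sets (Lemma \ref{join}). A density that starts at $1/k$ can increase in this way only $O(\log k)$ times.

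The difficulty is that the smaller sets need not contain clusters with matching colors. We therefore arrange the matches in advance. Each vertex receives a random forecast of the colors of $L$ nested clusters containing it, and we measure density only on pairs of vertices whose forecasts agree. An entropy argument (Lemma \ref{stable}) makes the forecasts insensitive to passing to subsets. One forecast pays for $L$ increments, which is not enough, so we use $M$ forecasts at widely separated scales. Lemma \ref{amplify} leads from one scale to the next. We run the increment argument backwards, as a sequence of improving upper bounds on the density of each color.

Passing to a subset with fewer usable colors is the basic step in \cite{KoMu,FoSu,CFLS2}. Our notion of pseudorandomness comes from the work of Kelley and Meka \cite{KeMe} and Kelley, Lovett and Meka \cite{KLM}. Lemma \ref{stable} is an entropy decrement argument in the spirit of \cite{Tao}. The choice of a maximal heavy partial word in Lemma \ref{amplify} is borrowed from lifting theorems \cite{GLMWZ} and the sunflower problem \cite{ALWZ}.

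The one external result that we need is a consequence of the main counting lemma of Filmus, Hatami, Hosseini and Kelman \cite[Section 2]{FHHK}.

\begin{lemma}[\cite{FHHK}]\label{count}
For each $m$ there are $0<\delta_0<1$ and $C_0$ such that the following holds. For $1\le i<j\le m$, let $E_{ij}\subset X_i\times X_j$ have density $\alpha_{ij}\ge\alpha>0$. Suppose that $E_{ij}$ has density less than $(1+\delta_0)\alpha_{ij}$ on every pair of subsets of depth at most $C_0\log^2(2/\alpha)$, and that every vertex of $X_i$ has degree more than $(1-\delta_0)\alpha_{ij}|X_j|$ in $E_{ij}$. Then there are $x_i\in X_i$ with $(x_i,x_j)\in E_{ij}$ for all $i<j$.
\end{lemma}

Throughout this section $\ell$ is a sufficiently large integer and $b=\ell^6$. A graph $E\subset X\times Y$ of density $\alpha$ is \emph{$(d,c)$-spread} if its density is at most $(1+c)\alpha$ on every pair of subsets of depth at most $d$. An \emph{$(h,d,c)$-cluster} of \emph{type} $(a_1,\dots,a_h)$ is a family of nonempty vertex sets $(X_v)_{v\in\{0,1\}^h}$, not necessarily disjoint, with the following property. Whenever $v$ and $v'$ first differ in coordinate $j$, there is a $(d,c)$-spread graph in $X_v\times X_{v'}$ of density at least $2^{-b-h}$ that consists of edges of color $a_j$. The depth of a cluster is the largest depth of its parts. Most of the work goes into the next statement.

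\begin{proposition}\label{prop}
For all integers $h\ge0$, $A\ge6$ and all $c>0$ there is $C$ such that the following holds for large $\ell$, with $\Delta=2^{C(\ell\log\ell)^{2/3}}$. If $k^h\le2^\ell$ and $n\ge2^{2\Delta}$, then every $k$-edge-coloring of $K_n$ contains an $(h,\ell^A,c)$-cluster of depth at most $\Delta$.
\end{proposition}

We will use a simple observation several times. Let $2^{-d}\le c\le1$, and let $H\ge0$ be a function on $X$ with $H(U)\le1+c$ for all $U$ of depth at most $d$. Then
\begin{equation}\label{excess}
\E_{x\in X}(H(x)-1)_+\le4c.
\end{equation}
To see this, apply the assumption to the set $\{H>1\}$, enlarged to size $\lceil c|X|\rceil$ if it is smaller and nonempty.

Our first lemma joins two clusters of the same type. Note that its hypothesis only involves restricting one side at a time.

\begin{lemma}\label{join}
For all $h\ge0$ and $c>0$ there is $0<\gamma<1$ such that the following holds for large $\ell$ and all $d\ge b$. Put $d^*=d\,b^{2\cdot4^h+1}$. Let $(X_v)$ and $(Y_v)$ be $(h,d^*,\gamma)$-clusters of the same type, and let $a$ be a color. Call $(U,W)$ admissible if $U$ and $W$ have depth at most $d^*$ in some $X_v$ and some $Y_{v'}$, respectively. Suppose that each admissible pair has a number $\phi(U,W)\le1+\gamma$ and a function $F=F_{U,W}:U\times W\to[0,2^{b/2}]$, supported on edges of color $a$, such that
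\[ F(U,W)\ge\phi(U,W)-\gamma,\qquad F(U',W)\le\phi(U',W)+\gamma,\qquad F(U,W')\le\phi(U,W')+\gamma \]
whenever $U'\subset U$, $W'\subset W$ and the pairs involved are admissible. If $\phi(X_v,Y_{v'})\ge1-\gamma$ for all $v,v'$, then there are subsets of the $X_v$ and $Y_v$, of depth at most $d^*$, that form an $(h+1,d,c)$-cluster.
\end{lemma}

\begin{proof}
In this proof $o(1)$ tends to zero with $\gamma$, and $b$ is large in terms of $\gamma$. Put $d_j=2d\,b^{2(4^h-j)}$. We treat the $4^h$ pairs $(X_v,Y_{v'})$ one at a time. In step $j$ we replace the two sets of the current pair by subsets of depth at most $d_{j-1}/4$ that carry a $(d_j,\gamma)$-spread graph in color $a$. The steps after step $j$ then use total depth at most $d_j/2$, and $d_0\le d^*$. We maintain $\phi\ge1-o(1)$ on all untreated pairs.

Let $(U,W)$ be the pair treated in step $j$, and let $F=F_{U,W}$. By \eqref{excess} we can scale down rows and then columns of $F$ so that all row and column averages are at most $1$, while the mean remains $1-o(1)$. Using level sets, write $F$ as a nonnegative combination of indicators of graphs, with coefficients of sum at most $2^{b/2}$. From each of these graphs, as long as its remaining density is at least $2^{-b}$, remove the edges in a rectangle $U'\times W'$ that maximizes
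\[ e(U',W')/(|U'||W'|)^{1-\theta},\qquad \theta=\gamma/(4d_j). \]
Comparison with $U\times W$ shows that the removed graph has density at least $2^{-b}$ in $U'\times W'$, and that $U'$ and $W'$ have depth at most $b/\theta\le d_{j-1}/4$. Comparison with subrectangles shows that it is $(d_j,\gamma)$-spread, and that every degree is at least $1-\theta$ times the average degree on its side.

The removed graphs account for all but $2^{-b/2}$ of the mean of $F$. Choose one of them with probability proportional to its contribution. By the bounds on degrees and on row and column averages, its sides satisfy
\[ \E\mu_{U'}\le(1+o(1))\mu_U,\qquad \E\mu_{W'}\le(1+o(1))\mu_W. \]
In particular $\|\E\mu_{U'}-\mu_U\|=o(1)$. Suppose that $H\ge0$ is a function on $U$ with mean $1-o(1)$ and with average at most $1+o(1)$ on all subsets of depth at most $d_{j-1}/4$. By \eqref{excess},
\[ \E H(U')\ge\E_{x\in U}\min(H(x),1)-o(1)\ge1-o(1). \]
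Since $H(U')\le1+o(1)$ always, we get $H(U')=1\pm o(1)$ with probability $1-o(1)$. The same holds for $W'$.

Every other pair of parts involves at most one of $U$ and $W$, say $U$. If it is an untreated pair $(U,Y)$, take $H(x)=F_{U,Y}(\{x\},Y)$ to obtain $\phi(U',Y)\ge1-o(1)$. If it already carries a spread graph, take for $H$ the degree divided by the average degree. The density of that graph then changes by a factor $1\pm o(1)$, so it stays spread with error $o(1)$ and with its depth parameter reduced by the depth of $U'$. Fix an outcome for which all of this holds.

After the last step, all the graphs are $(d,o(1))$-spread and have density at least $2^{-b-h-1}$. Indexing the parts by $0v$ and $1v$ gives the required cluster.
\end{proof}

We next show how to make a random labeling of vertices insensitive to passing to subsets. For a measure $m$ on $U\times\Sigma$, let $\bar m$ be its marginal on $\Sigma$. For $U'\subset U$, let $m|_{U'}$ be its restriction to $U'\times\Sigma$, multiplied by $|U|/|U'|$.

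A \emph{system} with alphabet $\Sigma$ is defined on all subsets of some vertex set that have at least a given size. It assigns to each such $U$ a nonempty compact convex set $\K(U)$ of measures on $U\times\Sigma$ whose marginal on $U$ is at most $\mu_U$. We require that
\[ \tfrac{|U'|}{|U|}\K(U')+\tfrac{|U''|}{|U|}\K(U'')\subset\K(U) \]
whenever $U$ is the disjoint union of two sets $U',U''$ in the domain. By putting the missing mass on an extra symbol, we view each member of $\K(U)$ as the law of a pair $(x,\sigma)$ with $x$ uniform in $U$. Let $m_U$ be a member that maximizes the entropy sum $H(\sigma\mid x)+H(\sigma)$.

A set $Z$ is \emph{$(d,\varepsilon)$-stable} for the system if there is a measure $m^*$ on $Z\times\Sigma$, with marginal on $Z$ at most $\mu_Z$, such that every $U$ of depth at most $d$ in $Z$ lies in the domain and satisfies
\[ \|m_U-m^*|_U\|\le\varepsilon,\qquad\|\bar m_U-\bar m^*\|\le\varepsilon. \]

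\begin{lemma}\label{stable}
Let $B,d\ge1$, $0<\varepsilon<1$ and $D=1000Bd/\varepsilon^2$, and let $|U_0|\ge2^D$. Suppose that some systems, whose alphabets satisfy $\sum_j\log(|\Sigma_j|+1)\le B$, are defined on all subsets of $U_0$ of depth at most $D$. Then one of these subsets is $(d,\varepsilon)$-stable for all the systems.
\end{lemma}

\begin{proof}
Let $\Phi(U)\in[0,2B]$ be the sum over the systems of the maximal entropy sums, and put $\theta=\varepsilon^2/(100d)$. Among subsets of depth at most $D$, choose $Y$ to minimize $\Phi(Y)+\theta\log(|U_0|/|Y|)$. Then $Y$ has depth at most $2B/\theta=D/5$. If $U\subset Y$ has relative size $\alpha\in[2^{-d-2},1/2]$, minimality gives
\[ \Phi(Y)-\alpha\Phi(U)-(1-\alpha)\Phi(Y\setminus U)\le\theta\Big(\alpha\log\tfrac1\alpha+(1-\alpha)\log\tfrac1{1-\alpha}\Big)\le5\theta\alpha d. \]
In each system, the entropy sum has nonpositive derivative at $m_Y$ in the direction of $\alpha m_U+(1-\alpha)m_{Y\setminus U}\in\K(Y)$. Equivalently, the two cross-entropies of this mixture relative to $m_Y$ (for $\sigma$ given $x$, and for $\sigma$) add up to at most the entropy sum of $m_Y$. Cross-entropy is linear in the mixture and equals entropy plus Kullback--Leibler divergence. So the left side above is at least $\alpha$ times the sum, over all systems, of
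\[ D_{\rm KL}(m_U\,\|\,m_Y|_U)+D_{\rm KL}(\bar m_U\,\|\,\bar m_Y), \]
where the extra symbol is included. By Pinsker's inequality, $\|m_U-m_Y|_U\|$ and $\|\bar m_U-\bar m_Y\|$ are at most $\sqrt{10\theta d}<\varepsilon/3$. Now take any $Z\subset Y$ of size $\lfloor|Y|/2\rfloor$, with $m^*=m_Y|_Z$. The two estimates for $U=Z$ give $\|\bar m^*-\bar m_Y\|\le2\varepsilon/3$, so $Z$ is stable.
\end{proof}

We now define the weighted densities that we work with. Fix a vertex set $V$. A \emph{row} $i$ consists of an alphabet $\Theta_i$, a distribution $\pi_{i,x}$ on $\Theta_i$ for each $x\in V$, and a reference distribution $\pi_i$ on $\Theta_i$ whose probabilities are all at least $2^{-\ell^2}$. There will be at most $\ell^3$ rows. For a set $I$ of rows, a \emph{word} $T$ has one entry from $\Theta_i$ for each $i\in I$, and a \emph{table} $S$ has $r=\ell^{10}$ such entries for each $i\in I$. We write $\pi_x$ and $\pi$ for the product distributions, both on words and on tables. Thus $\pi(T)\ge2^{-\ell^5}$.

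For a measure $\nu$ on $V$, put $\lambda_\nu(x,S)=\nu(x)\pi_x(S)$, and abbreviate $\lambda_{\mu_U}$ to $\lambda_U$. A measure $u$ on pairs $(x,S)$ is \emph{tame on $U$} if $u\le\lambda_U$ and $\bar u\le\pi$. Let $u^\circ$ be the measure on pairs $(x,T)$ obtained from $u$ by choosing one entry from each row, uniformly and independently. For a fixed color $a$, let $N_a(x)$ be the neighborhood of $x$ in color $a$, and define the symmetric bilinear form
\[ \langle u,w\rangle=\sum_{x,T}u^\circ(x,T)\varphi_{w,x}(T),\qquad\text{where}\quad \varphi_{w,x}(T)=\sum_{y\in N_a(x)}\frac{w^\circ(y,T)}{\pi(T)}. \]
If $w$ is tame, then $\varphi_{w,x}\le1$. For a function $\varphi$ on words, let $\hat\varphi(S)$ be its average over the words chosen from $S$. Then $\langle u,w\rangle=\sum u(x,S)\hat\varphi_{w,x}(S)$.

The color $a$ is \emph{$(I,N,\rho)$-small} in $V$ if, for every $w$ that is tame on a subset of $V$ of size at least $N$, all but at most $N$ vertices $x\in V$ satisfy $\|\hat\varphi_{w,x}\|_{L^2(\pi_x)}\le\rho$. For such $w$, the Cauchy--Schwarz inequality gives
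\begin{equation}\label{small}
\langle e,w\rangle\le\rho\sqrt{|e|\,|\nu|}+N\max_x\nu(x)\qquad\text{whenever }0\le e\le\lambda_\nu.
\end{equation}
The next lemma says that smallness can be checked on one tame measure of our choice for each set.

\begin{lemma}\label{amplify}
Let $\rho\ge2^{-3\ell}$. Suppose that for every $I'\subset I$ with $|I\setminus I'|\le3\ell$, and every $U\subset V$ with $|U|\ge N$, there is a measure $u_U^{I'}$ for the rows $I'$ that is tame on $U$ and has mass at least $15/16$. Suppose also that $\langle u_U^{I'},u_W^{I'}\rangle\le\rho$ for all such $I',U,W$. Then $a$ is $(I,2^{\ell^8}N,128\rho)$-small in $V$.
\end{lemma}

\begin{proof}
For a function $\varphi\ge0$ on words, put
\[ [\varphi]_x=\max_{J,\,T_J}\ 32^{-|J|}\,\E_{T'\sim\pi_x}\varphi(T_J,T'), \]
where $J$ is a possibly empty set of rows, $T_J$ is a word on $J$, and $T'$ fills the other rows. We first note that
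\begin{equation}\label{moment}
\|\hat\varphi\|_{L^2(\pi_x)}\le\|\hat\varphi\|_{L^b(\pi_x)}\le(1+32b/r)^{\ell^3}[\varphi]_x\le2[\varphi]_x.
\end{equation}
Indeed, $\E\hat\varphi^b$ is the expected product of $\varphi$ over $b$ words chosen independently from $S\sim\pi_x$. Expose these words in turn. Given the earlier ones, the set $J$ of rows in which the next word reuses a position contains each row independently with probability at most $b/r$. Its other entries are fresh. So the conditional expectation of the next factor is at most $\E32^{|J|}[\varphi]_x$, which proves \eqref{moment}.

Call $(I',w,N',\tau)$ a \emph{violation} if $w$ is tame for the rows $I'$ on a set $W$ of size at least $N'$, and at least $N'$ vertices have $[\varphi_{w,x}]_x\ge\tau$. If the lemma fails, then \eqref{moment} gives a violation $(I,w,2^{\ell^8}N,64\rho)$. We show how to pass from one violation with $\tau\ge4\rho$ to another.

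There are at most $2^b$ pairs $(J,T_J)$. So the maximum is attained at the same pair for a set $U$ of at least $2^{-b}N'$ of the vertices in question. Since $\varphi_{w,x}\le1$, we have $32^{|J|}\tau\le1$. For $x\in U$, the function $\varphi'_x=\varphi_{w,x}(T_J,\cdot)$ has $\pi_x$-mean $s_x\ge32^{|J|}\tau$, and $[\varphi'_x]_x=s_x$ by maximality. Let $u=u_U^{I'\setminus J}$. Since $\lambda_U-u$ has mass at most $1/16$, Cauchy--Schwarz and \eqref{moment} give
\[ \sum u(x,S)\hat\varphi'_x(S)/s_x\ge1-2\sqrt{1/16}=1/2. \]
Let $w'$ be obtained from $w$ by choosing one entry from each row in $J$, restricting to the outcome $T_J$, discarding these rows, and dividing by $\pi(T_J)$. Then $\varphi'_x=\varphi_{w',x}$, $|w'|\le1$ and $w'\le2^b\lambda_W$. With $\tau'=32^{|J|}\tau/16$ we have shown that
\begin{equation}\label{link}
8\tau'\le\langle u,w'\rangle=\sum w'(y,S)\hat\varphi_{u,y}(S).
\end{equation}
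By H\"older's inequality and \eqref{moment}, the vertices $y$ with $[\varphi_{u,y}]_y<\tau'$ contribute at most $(2^b(2\tau')^b)^{1/b}=4\tau'$ to the last sum. Each other vertex contributes at most $2^b/|W|$, so there are at least $4\tau'2^{-b}|W|\ge2^{-2b}N'$ of them. Hence $(I'\setminus J,u,2^{-2b}N',\tau')$ is a violation.

Now iterate. The first step gives $\tau'\ge4\rho\,2^{|J|}$. In every later step $w$ is one of the given measures. So $J=\emptyset$ is impossible there, as \eqref{link} would give $\langle u,w\rangle\ge\tau/2>\rho$. Thus every later step has $J\ne\emptyset$ and $\tau'\ge2^{|J|}\tau$. The inequality $32^{|J|}\tau\le1$ now shows that at most $3\ell$ rows are ever dropped, including those of the current step. Also $2b(3\ell+2)\le\ell^8$, so the sets remain large enough for $3\ell+2$ steps. The measures we use are therefore available throughout, yet these steps drop more than $3\ell$ rows, a contradiction.
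\end{proof}

With these lemmas in hand, we can carry out the induction.

\begin{proof}[Proof of Proposition \ref{prop}]
For $h=0$ the whole vertex set is a cluster. Assume the statement for $h$, fix $A$ and $c$, and let $k^{h+1}\le2^\ell$. Take $\gamma$ and $d^*$ from Lemma \ref{join} with $d=\ell^A$. Below, a cluster is an $(h,d^*,\gamma)$-cluster. Let $\Delta\ge d^*$ be the depth that the induction hypothesis provides for these clusters. Set
\begin{gather*}
c_1=\gamma/4^{h+1},\qquad M=\lceil(\ell^2/\log\ell)^{1/3}\rceil,\qquad L=\lceil3\ell/(c_1M)\rceil,\qquad\eta=2^{-\ell/M},\\
\delta=\ell^{-30},\qquad\xi=\delta\eta^L/2,\qquad\varepsilon=(2^{-L}\xi)^3,\qquad D_t=\ell^{80(2M-t)}\Delta/\varepsilon^3\quad(0\le t\le2M).
\end{gather*}
Here $1/\varepsilon$ exceeds every fixed power of $\ell$, and
\[ \log D_0=O(M\log\ell+\ell^2/M^2+\log\Delta)=O((\ell\log\ell)^{2/3}). \]
So it suffices to reach a contradiction from the assumption that $n\ge2^{4D_0}$ and there is no $(h+1,\ell^A,c)$-cluster of depth at most $2D_0$. From now on $o(1)$ refers to $\ell\to\infty$.

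We will keep a list of at most $\ell^2$ systems, each with an alphabet of size less than $2^{\ell^{16}}$. A cluster is \emph{stable} if it has depth at most $\Delta$ in a set that is $(2\Delta,\varepsilon)$-stable for every system on the list.

\step{The stages.} We construct sets $V(K_n)=V_0\supset V_1\supset\cdots$, where $V_{t+1}$ has depth at most $D_t$ in $V_t$. Each stage is a success or a failure, and we stop after $M$ successes. At the start of stage $t$, after $s$ successes, the following will hold, with depths measured in $V_t$.
\begin{enumerate}
\item[(i)] The list has at most $t(L+1)$ systems, each defined on all sets of depth at most $D_t$. There is a set $P$ of at most $2^\ell\eta^{t-s}$ types that contains the type of every stable cluster of depth at most $D_t$.
\item[(ii)] There are $s\ell^2$ rows. Each satisfies $\|\E_{x\in U}\pi_{i,x}-\pi_i\|\le6\delta$ for all $U$ of depth at most $4D_t$.
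\item[(iii)] Every color is $(I,2^{-2D_t}|V_t|,2^{-2\ell s/M})$-small in $V_t$, for every set $I$ that omits at most $3\ell(M-s)$ rows.
\end{enumerate}
These statements are trivial for $t=0$. By Lemma \ref{stable} and the induction hypothesis, $V_t$ contains a stable cluster of depth at most $D_{2M}$. Hence $P\neq\emptyset$ and $t-s\le M$, so we stop at some $t\le2M$.

Property (ii) extends from single entries to whole tables:
\begin{equation}\label{tables}
\|\bar\lambda_U-\pi\|\le\ell^{-16}\qquad\text{for all $U$ of depth at most }3D_t.
\end{equation}
To see this, sample $(x,S)$ from $\lambda_U$ and expose the at most $\ell^{13}$ entries of $S$ in turn. At each step, the chance of seeing an entry of conditional probability below $\delta2^{-\ell^2}$ is at most $\delta$. Until this happens, the conditional law of $x$ is at most $2^{\ell^{16}}\mu_U$. A distribution bounded by $1/N$, for an integer $N$, is a convex combination of uniform distributions on $N$-element sets. So this law is a convex combination of distributions $\mu_Z$ with $Z$ of depth at most $4D_t$, and the law of the next entry is within $6\delta$ of its reference distribution. Summing the errors proves \eqref{tables}. It follows that for these $U$ the measure
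\[ u_U(x,S)=\lambda_U(x,S)\min\{1,\pi(S)/\bar\lambda_U(S)\} \]
is tame on $U$ and has mass at least $1-\ell^{-16}$.

\step{New systems.} Suppose that $s<M$, and put $D=D_t/(L+2)$ and $\zeta=1/(\eta|P|)$. We try to add systems $\K_0,\dots,\K_L$ to the list, one at a time. The system $\K_j$ will be defined on the sets of depth at most $D_t-jD$, and its symbols will be pairs $(\vartheta,S)$, where $\vartheta\in P^j$ and $S$ is a table on the current rows. Write $m_U^j$ for its entropy maximizers.

Let $\K_0(U)$ consist of all nonnegative combinations $\sum_Z\alpha_Zu_Z$, over sets $Z$ of depth at most $D_t$, with $\sum_Z\alpha_Z\mu_Z=\mu_U$.

Suppose that $\K_0,\dots,\K_{j-1}$ are on the list. Consider the stable clusters $X=(X_v)$ of depth at most $D_t-(j-1)D$. Their types lie in $P$. Let $\mu_X$ and $m_X^{j-1}$ be the averages over $v$ of $\mu_{X_v}$ and $m_{X_v}^{j-1}$. A \emph{packing} of $U$ is a choice of weights $\alpha_X\ge0$ on these clusters such that $\sum\alpha_X\mu_X\le\mu_U$ and the clusters of any one type have total weight at most $\zeta$.

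If some $U$ of depth at most $D_t-jD$ has no packing of total weight at least $1-\delta$, then the stage is a failure. In this case take a packing of $U$ of maximum weight. Let $V_{t+1}$ be the set of vertices at which $\sum\alpha_X\mu_X<\mu_U$, so that $|V_{t+1}|\ge\delta|U|$. Replace $P$ by the set of types of weight exactly $\zeta$, of which there are at most $\eta|P|$. A set of depth at most $D_{t+1}$ in $V_{t+1}$ has depth at most $D_t-(j-1)D$ in $V_t$. So a stable cluster of depth at most $D_{t+1}$ in $V_{t+1}$ has its type in the new $P$, since otherwise we could increase its weight. This gives (i) at stage $t+1$, while (ii) and (iii) are inherited.

Otherwise, let $\K_j(U)$ consist of the measures $\sum\alpha_X\,\mathbf1_{\mathrm{type}(X)}\otimes m_X^{j-1}$ that arise from packings of $U$ of total weight at least $1-\delta$. Here the type of $X$ becomes the first coordinate of $\vartheta$. This is a system, because the conditions on packings are preserved under convex combinations.

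If we reach $\K_L$, then the stage is a success, and we assume this from now on. For a measure $m$ on triples $(x,\vartheta,S)$, let $m_\vartheta$ be its slice at $\vartheta$. By induction on $j$ we have $|m_U^j|\ge1-2\ell^{-16}$, and there are coefficients $\alpha_{Z,\vartheta}\ge0$ with
\begin{equation}\label{slices}
m^j_{U,\vartheta}=\sum_Z\alpha_{Z,\vartheta}u_Z,\qquad\sum_Z\alpha_{Z,\vartheta}\le\zeta^j,\qquad\sum_{Z,\vartheta}\alpha_{Z,\vartheta}\mu_Z\le\mu_U.
\end{equation}

\step{The density bound.} Fix a color $a$ and a set $I$ as in (iii), and put $\rho=2^{-2\ell s/M}$. In $\langle\cdot,\cdot\rangle$ we ignore the rows outside $I$; forgetting rows preserves tameness. For $\psi:P^j\to[0,1]$, define
\[ B(m,m')=\zeta^{-j}\sum_\vartheta\psi(\vartheta)\langle m_\vartheta,m'_\vartheta\rangle,\qquad Q(m,m')=\zeta^{-j}\sum_\vartheta\psi(\vartheta)|m_\vartheta||m'_\vartheta|. \]
We claim that for $0\le j\le L$, all $\psi$, and all $U,W$ in the domain of $\K_j$,
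\begin{equation}\label{key}
B(m_U^j,m_W^j)\le\rho_j\big(Q(m_U^j,m_W^j)+\xi\big),\qquad\text{where }\rho_j=8(1-c_1)^j\rho.
\end{equation}
For $j=0$ this holds because \eqref{small} gives $\langle u_Z,u_{Z'}\rangle\le2\rho$, and all masses are at least $1/2$. Assume \eqref{key} for some $j<L$, and drop the superscript $j$.

We need an error estimate. Suppose that $U'\subset U$ and $W$ are in the domain, and that $0\le e\le m_U|_{U'}$ and $|e|\le\varepsilon$. By \eqref{slices}, we have $e_\vartheta\le\lambda_{\nu_\vartheta}$ for some measures $\nu_\vartheta$ with $\sum\nu_\vartheta\le\mu_{U'}$. Apply \eqref{small} to $e_\vartheta$ and each $u_Z$ in $m_{W,\vartheta}$, and sum over $\vartheta$ using Cauchy--Schwarz. This gives
\begin{equation}\label{error}
B(e,m_W)\le\rho\sqrt\varepsilon+|P|^j2^{-D_t}\le2\rho\sqrt\varepsilon=o(\rho_j\xi).
\end{equation}

Let $X$ and $Y$ be two clusters of the same type among those used to define $\K_{j+1}$, and put $\Omega=\rho_j(Q(m_X,m_Y)+\xi)$. We show that
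\begin{equation}\label{gain}
B(m_X,m_Y)\le(1-c_1)\Omega.
\end{equation}
Suppose not. We check the hypotheses of Lemma \ref{join} with $\phi(U,W)=B(m_U,m_W)/\Omega$. For an admissible pair $(U,W)$, stability gives $\|\bar m_U-\bar m_X\|\le2\varepsilon$ and $\|\bar m_W-\bar m_Y\|\le2\varepsilon$. All slices have mass at most $\zeta^j$, so $Q(m_U,m_W)\le Q(m_X,m_Y)+4\varepsilon$. Hence $\phi(U,W)\le1+o(1)$ by \eqref{key}. The average of the $4^h$ numbers $\phi(X_v,Y_{v'})$ exceeds $1-c_1$, so each of them is at least $1-\gamma$.

Let $m^*$ be the measure belonging to the stable set that contains $X$, and put $\tilde m_U=\min(m_U,m^*|_U)$. Define $\tilde m_W$ in the same way from $Y$, and set
\[ F_{U,W}(x,y)=B\big(\tilde m_U|_{\{x\}},\tilde m_W|_{\{y\}}\big)/\Omega. \]
This function is supported on color $a$ and is at most $|P|^j2^{\ell^5}/(\rho_j\xi)\le2^{b/2}$. The measures $m_U-\tilde m_U$ and $m_W-\tilde m_W$ have mass at most $\varepsilon$, so \eqref{error} gives $F_{U,W}(U,W)\ge\phi(U,W)-o(1)$. Now let $(U',W)$ be admissible with $U'\subset U$, and let $e=(\tilde m_U|_{U'}-m_{U'})_+$. Then $e\le m_U|_{U'}$, and $|e|\le\varepsilon$ because $\tilde m_U|_{U'}\le m^*|_{U'}$. So
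\[ F_{U,W}(U',W)\le\big(B(m_{U'},m_W)+B(e,m_W)\big)/\Omega\le\phi(U',W)+o(1). \]
The condition for subsets of $W$ is symmetric. Lemma \ref{join} now produces an $(h+1,\ell^A,c)$-cluster of depth at most $2D_0$ in $K_n$, contrary to our assumption. This proves \eqref{gain}.

Let $(\alpha_X)$ and $(\alpha'_Y)$ be the packings that give $m_U^{j+1}$ and $m_W^{j+1}$. Then
\[ B(m_U^{j+1},m_W^{j+1})=\sum_{\beta\in P}\ \sum_{X,Y\text{ of type }\beta}\zeta^{-1}\alpha_X\alpha'_Y\,B(m_X^j,m_Y^j), \]
where the weight function on the right is $\psi(\beta,\cdot)$. The same identity holds for $Q$. The coefficients $\zeta^{-1}\alpha_X\alpha'_Y$ have sum at most $1$, so \eqref{gain} gives \eqref{key} for $j+1$.

\step{New rows.} The system $\K_L$ is defined on the sets of depth at most $2D$. By Lemma \ref{stable}, there is a set $V_{t+1}$ of depth at most $D$ that is $(4D_{t+1},\delta)$-stable for $\K_L$, with a measure $m^*$. Property (i) holds at stage $t+1$ with the same $P$.

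Define a row, indexed by $0$, on the alphabet $P^L\cup\{*\}$ as follows. Let $\pi_{0,x}$ be the $\vartheta$-marginal of $m^*|_{\{x\}}$, with the missing mass placed on $*$. Let $\pi_0$ be the mixture of $\E_{x\in V_{t+1}}\pi_{0,x}$ and the uniform distribution, with weights $1-\delta$ and $\delta$. Then $\pi_0\ge\delta/(2|P|^L)\ge2^{-\ell^2}$. Add $\ell^2$ copies of this row. Stability gives (ii) at stage $t+1$, and hence also \eqref{tables}. It remains to verify (iii). Depths are now measured in $V_{t+1}$.

For $Z$ of depth at most $4D_{t+1}$, obtain $m'_Z$ from $m_Z^L$ by deleting the slices with $|m^L_{Z,\vartheta}|>2\pi_0(\vartheta)$. By \eqref{slices}, $m_Z^L$ is within $O(\ell^{-16})$ of a measure of the form $\nu_\vartheta(x)\pi_x(S)$. By stability, its $(x,\vartheta)$-marginal is within $O(\ell^{-16})$ of $\mu_Z(x)\pi_{0,x}(\vartheta)$, and so its $\vartheta$-marginal is within $O(\ell^{-16})$ of $\pi_0$. Therefore
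\begin{equation}\label{close}
m'_Z\text{ is within }O(\ell^{-16})\text{ of }\mu_Z(x)\pi_{0,x}(\vartheta)\pi_x(S).
\end{equation}
Apply \eqref{key} with $j=L$, taking $\psi(\vartheta)=\delta/(2|P|^L\pi_0(\vartheta))$ on the slices kept in $m'_Z$ and $\psi=0$ elsewhere. For any two such sets $Z,Z'$, and any set $I$ of old rows as in (iii), we get
\begin{equation}\label{root}
\sum_\vartheta\frac{\langle m'_{Z,\vartheta},m'_{Z',\vartheta}\rangle}{\pi_0(\vartheta)}\le\rho_L\Big(2+\frac{2|P|^L\zeta^L\xi}{\delta}\Big)=3\rho_L.
\end{equation}

We now construct the measures needed in Lemma \ref{amplify}. Let $I'$ omit at most $3\ell(M-s)$ of the old and new rows. As $3\ell M<\ell^2$, the set $I'$ consists of a set $I$ of old rows as in (iii), one new row which we call row $0$, and a set $J$ of further new rows. Let $U$ have depth at most $3D_{t+1}$. We write $R$ and $S$ for the parts of a table in the rows $J$ and $I$, and we forget the rows outside $I$ in $m'_Z$.

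Call $R$ typical if $1/2\le\bar\lambda_U(R)/\pi(R)\le2$. By \eqref{tables}, the atypical $R$ have mass $O(\ell^{-16})$ under $\lambda_U$. Given a typical $R$, the law of $x$ is at most $2^{\ell^{16}}\mu_U$, so it is a convex combination of distributions $\mu_Z$ with $Z$ of depth at most $4D_{t+1}$. Let $m_R$ be the same combination of the measures $m'_Z$. Put $\omega(x,R,\vartheta,S)=\bar\lambda_U(R)m_R(x,\vartheta,S)$ for typical $R$, and $\omega=0$ otherwise. By \eqref{close}, $\omega$ is within $O(\ell^{-16})$ of
\[ \omega_0(x,R,\vartheta,S)=\mu_U(x)\pi_x(R)\pi_{0,x}(\vartheta)\pi_x(S). \]
Let $u_U^{I'}$ be $\lambda_U$ multiplied by $\min\{1,\pi/\bar\lambda_U\}$ and, for each of the $r$ entries $\vartheta$ in row $0$, by $\min\{1,\omega/\omega_0\}$ evaluated at $(x,R,\vartheta,S)$. This measure is tame on $U$ and has mass $1-O(r\ell^{-16})\ge15/16$.

If we keep only one entry of row $0$, then $u_U^{I'}$ becomes a measure that is at most $\omega$. Consequently, for each word $T_J$ on $J$, the slice of $(u_U^{I'})^\circ$ at $T_J$ is at most $2\pi(T_J)$ times a convex combination of the measures $(m'_Z)^\circ$. By \eqref{root},
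\[ \langle u_U^{I'},u_W^{I'}\rangle\le\sum_{T_J}4\pi(T_J)\cdot3\rho_L\le96\cdot2^{-3\ell/M}\rho\le\frac{2^{-2\ell(s+1)/M}}{128}. \]
Lemma \ref{amplify}, with $N=2^{-3D_{t+1}}|V_{t+1}|$, now gives (iii) at stage $t+1$ with $s+1$ successes.

\step{The contradiction.} After $M$ successes, let $u=u_{V_t}$, using all rows. By (iii) and \eqref{small}, each of the $k\le2^\ell$ colors has $\langle u,u\rangle\le2^{-2\ell}+2^{-2D_t}$. So these quantities have sum $o(1)$. On the other hand, every pair of distinct vertices has a color. By Cauchy--Schwarz, the same sum equals
\[ \sum_T\frac{\big(\sum_xu^\circ(x,T)\big)^2-\sum_xu^\circ(x,T)^2}{\pi(T)}\ge|u|^2-\frac{2^{\ell^5}}{|V_t|}\ge\frac12. \]
This contradiction completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tree}]
Let $m=2^h$, take $\delta_0$ from Lemma \ref{count}, and let $c$ be sufficiently small in terms of $h$. Choose a large enough $\ell=O_h(\log k)$ with $k^h\le2^\ell$. If $C$ is large, then Proposition \ref{prop} gives an $(h,b^3,c)$-cluster. List its parts as $X_1,\dots,X_m$, with spread graphs $E_{ij}$ of densities $\alpha_{ij}\ge2^{-b-h}$.

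For $i=m-1,\dots,1$ in turn, delete from $X_i$ every vertex that, for some $j>i$, is joined in $E_{ij}$ to less than a $(1-\delta_0/2)\alpha_{ij}$ fraction of the current set $X_j$. Let $o(1)$ tend to zero with $c$. Suppose that only an $o(1)$ fraction of $X_j$ has been deleted. By \eqref{excess} applied to the degrees in $X_j$, the graph $E_{ij}$ has lost only an $o(1)$ fraction of its edges. By \eqref{excess} applied to the degrees in $X_i$, all but an $o(1)$ fraction of $X_i$ is then joined to a $(1\pm o(1))\alpha_{ij}$ fraction of the current $X_j$. By induction, every part loses only an $o(1)$ fraction of its vertices, and every density changes by a factor $1\pm o(1)$.

Since $b^3$ is much larger than $C_0(b+h+2)^2$, Lemma \ref{count} applies to the remaining sets. It gives one vertex in each part, with every pair joined by an edge of the prescribed color. In particular, these vertices are distinct.
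\end{proof}

\section{The Polylogarithmic Threshold}\label{sec:threshold}

Here we deduce Corollary \ref{threshold}. Its first half is the standard binary coloring (see, e.g., \cite{CFLS2}), which we recall for completeness.

\begin{proof}[Proof of Corollary \ref{threshold}]
Label the vertices by distinct binary strings of length $\lceil\log n\rceil$, and color each edge by the first position in which its labels differ. Every color class is bipartite, so a clique that uses $j$ colors has at most $2^j$ vertices. Hence every $K_p$ uses at least $\lceil\log p\rceil$ colors.

Now let $q>h=\lceil\log p\rceil$. The $2^h\ge p$ vertices in Theorem \ref{tree} span at most $h<q$ colors. So a $(p,q)$-coloring of $K_n$ with $k$ colors must have $\log\log n<C(\log k\log\log k)^{2/3}$. Solving for $k$ gives the stated bound.
\end{proof}

In particular, $f(n,2a,a+1)=(\log n)^{\omega(1)}$ for every $a\ge2$. For these parameters, a lower bound of order $\log n$ was stated in \cite{FoSu}.

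\section{Concluding Remarks}\label{sec:remarks}

Since $K_4$ has chromatic number four, Theorem \ref{main} also applies to the chromatic problem of \cite{CFLS2}. In the notation of that paper, it improves $F_\chi(k,4,3)\le2^{O(\sqrt{k\log k})}$ to $F_\chi(k,4,3)\le2^{k^{o(1)}}$.

We have not determined the order of $g(k)$. Together with Mubayi's construction, Theorem \ref{main} gives
\[ (2-o(1))\log\log k\le\log\log g(k)\le C(\log k\log\log k)^{2/3}. \]
The natural next goal is a quasipolynomial bound $g(k)\le2^{(\log k)^{O(1)}}$, which we were unable to prove. Our argument has two costs. Each of the $M$ scales multiplies the depth by a power of $\ell$, and the forecasts must be stable to accuracy $\eta^{O(L)}$, where $ML$ has order $\ell$. Balancing $M\log\ell$ against $\ell^2/M^2$ produces the exponent $2/3$. A quasipolynomial bound by this route would require matching clusters through about $\log k$ nested rounds while using only a bounded number of scales.

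\end{document}
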